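# The Levi Condition for Characteristics of Variable Multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for $C^\infty$ well posedness of the Cauchy problem for scalar hyperbolic operators of any order with real analytic coefficients in two independent variables. Nothing is assumed about the multiplicity or the smoothness of the characteristic roots. When the condition fails, the problem is already ill posed in some Gevrey class. The same condition characterizes well posedness in every dimension when the analytic coefficients depend only on time.

**MSC Classification.** 35L30, 35L80

**Keywords.** Weakly hyperbolic, Levi condition, analytic coefficients, characteristics of variable multiplicity.

## 1. Introduction

Consider, near the origin of $\mathbb R^2$, the Cauchy problem

$$Pu=\sum_{a+b\le m}p_{ab}(t,x)D_t^aD_x^bu=f,\qquad D_t^ku(t_0,\cdot)=g_k,\quad 0\le k<m.\tag{1.1}$$

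Here $D=-i\partial$, $p_{m0}=1$, and the coefficients are real analytic with complex values. We assume that $P$ is **hyperbolic**, so that its principal symbol is

$$p=\prod_{j=1}^m\big(\tau+\sigma_j(t,x)\xi\big)\qquad\text{with real }\ \sigma_1\le\dots\le\sigma_m .$$

Bronshtein [2] proved well posedness in the Gevrey classes $\mathcal G^s$ with $s$ near 1, whatever the lower order terms. Colombini, Nishitani and Rauch [4] obtained such results for systems by symmetrization. For large $s$, and in $C^\infty$, the lower order terms matter. The problem of deciding which ones are admissible goes back to E. E. Levi [14].

For constant multiplicities it was solved by Levi, A. Lax [13], Mizohata–Ohya [15], Flaschka–Strang [8] and Chazarain [3]. For constant coefficients, Svensson [19] proved that $P$ is well posed exactly when it is weaker than $p$. For variable multiplicities, Ivrii–Petkov [11] found general necessary conditions. Nishitani obtained necessary and sufficient conditions in two variables, with analytic coefficients, for second order equations [16] and $2\times2$ systems [17].

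Results for arbitrary order, such as [5], [9], [10], [12], [18], impose structural conditions on the roots. For time dependent coefficients, Wakabayashi [20] gave sufficient conditions at order two, which are necessary when the space dimension is at most two or the principal coefficients are semialgebraic. In [21] and later work he treated multiplicities up to three.

We solve the problem in two variables for every order. If $\beta$ is a function of $t$, the field $Z=D_t+\beta(t)D_x$ commutes with $D_x$. Every differential operator $B$ then has a unique expression

$$B=\sum c_{ab}(t,x)\,Z^aD_x^b.\tag{1.2}$$

**Definition 1.1.** $B$ is **dominated by $p$** if there are a neighborhood $\omega$ of the origin and constants $C_n$ with the following property. Let $\gamma$ be a real polynomial of degree at most $n$ whose graph over a compact interval $I$ lies in $\omega$. Take $\beta=\gamma'$ in (1.2). Then for all $\xi>0$,

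$$\sum_{a,b}|I|^{-a}\xi^b\max_{I}|c_{ab}(t,\gamma(t))|\ \le\ C_n\max_{I}\prod_{j=1}^m\Big(|I|^{-1}+\xi\,|\sigma_j(t,\gamma(t))-\gamma'(t)|\Big).\tag{L}$$

We say that $P$ **satisfies (L)** if it is dominated by its own principal symbol.

For $B=P$, the terms with $a+b=m$ on the left have a sum comparable to the right side. So (L) can be written without the roots. It says that along every curve, and on every time scale, the lower order terms are weaker than the principal part.

**Theorem 1.1.** *The following are equivalent.*

(i) *There is a neighborhood $\omega$ of the origin such that, for every $s>1$ and $f\in\mathcal G^s_0(\mathbb R^2)$, problem (1.1) with $t_0=0$ and $g_k=0$ has a solution in $C^m(\omega)$.*

(ii) *$P$ satisfies (L).*

(iii) *There are a rectangle $\omega=\{|t|<T_0,\ |x|<\rho_0\}$ and an integer $\ell$ such that, for $|t_0|<T_0$ and all data in $C_0^\infty$, problem (1.1) has a solution $u\in C^\infty(\omega)$ with*

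$$\|u\|_{C^n(\omega)}\le C_n\Big(\|f\|_{H^{n+\ell}}+\sum_k\|g_k\|_{H^{n+\ell}}\Big),\qquad n\ge0.$$

Local uniqueness follows from Holmgren's theorem. The second result allows any number of space variables.

**Theorem 1.2.** *Let $P(t,D_t,D_x)$ be a hyperbolic operator of order $m$ on $[0,T]\times\mathbb R^d$, monic in $D_t$, with coefficients analytic near $[0,T]$. The Cauchy problem with data at $t=0$ is well posed in $C^\infty([0,T]\times\mathbb R^d)$ if and only if the operators in two variables*

$$P_\vartheta=P(t,D_t,\vartheta D_y),\qquad \vartheta\in S^{d-1},$$

*satisfy (L) for $I\subset[0,T]$ and $\max_I|\gamma|\le1$, with constants independent of $\vartheta$.*

**Remark 1.1.** If $P$ is well posed and $B$ is analytic of order less than $m$, then $P+B$ is well posed exactly when $B$ is dominated by $p$. The admissible lower order terms therefore form an affine space, possibly empty.

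**Remark 1.2.** Analyticity cannot be replaced by smoothness. The ill posed operator $D_t^2-a(t)D_x^2$ of Colombini–Spagnolo [6] satisfies (L). We treat only scalar operators, and the proof gives no value for $\ell$.

The idea of the proof of sufficiency is as follows. At frequency $\lambda$, each root is given a rate $W_j$. Condition (L) limits the growth along a characteristic to $\exp(C\int W_j\,dt)$, which is a power of $\lambda$. As in Nishitani's work, the weights are built from the Puiseux roots of a discriminant.

At higher order, different families can cross one such curve in opposite directions, so each root needs its own weight. Two weights differ greatly only where the roots are well separated, and there differential operators of high order distinguish the families. A compactness argument then reduces the estimate to one for an ordinary differential equation. Necessity combines the rescaling method of [11] with a Puiseux argument in the spirit of [19].

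## 2. Geometry of the characteristics

### 2.1. Puiseux curves

The $\sigma_j$ are locally Lipschitz [1]. A **$j$-characteristic** is a solution of $\dot x=\sigma_j(t,x)$. In Sections 2–4 we work in $0<t\le2T$, $|x|\le2\rho$, where $\rho$ is small and fixed and $T$ is small. The region $t<0$ is treated by reflection. In Sections 2 and 3, constants depend only on $P$ and on the orders of differentiation involved.

The polynomial $\prod_{j,l}(X-\sigma_j+\sigma_l)$ has analytic coefficients. Let $\Delta$ be its lowest coefficient that is not identically zero. At complex points where $\Delta\ne0$, the roots have locally constant multiplicity and are holomorphic. By the theorems of Weierstrass and Puiseux, $\Delta$ is a unit times $t^k\prod_Y(x-Y(t))$, where the $Y$ are convergent Puiseux series vanishing at $0$.

Let $\mathcal Y$ consist of $0$ and the real parts of the $Y$. For $y\in\mathcal Y$ put

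$$z_y=x-y(t),\qquad \sigma_j^y(t)=\sigma_j(t,y(t)),\qquad v_j^y=\sigma_j^y-y'.$$

Each $v_j^y$ is zero or a Puiseux series with leading exponent greater than $-1$. Along a $j$-characteristic, $\dot z_y=v_j^y+O(|z_y|)$. Hence $z_y$ has isolated zeros there or vanishes identically. For any fixed Puiseux series $g$ and small $t>0$,

$$|g(t')-g(t)|\le C|g(t)|\,|t'-t|/t,\qquad t'\in\mathbb C,\quad |t'-t|\le t/2.\tag{2.1}$$

We call $y$ **nearest** to $(t,x)$ if it minimizes $|z_y|$.

**Lemma 2.1.** *Let $y$ be nearest to $(t,x)$, with $z=z_y\neq0$. The functions $\sigma_j(t',y(t')+z')$ extend holomorphically to the box $|t'-t|<ct$, $|z'-z|<c|z|$. In this box,*

$$|\sigma_j-\sigma_l|\le C|\sigma_j-\sigma_l|(t,x),\qquad |\sigma_j-\sigma_j^y(t')|\le C|z|.$$

**Proof.** For each $Y$ we have $|x-Y(t)|\ge|z|$, so $|y(t)-Y(t)|\le2|x-Y(t)|$. By (2.1), $\Delta$ has no zero in the box when $c$ is small. This gives the extension.

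Let $f$ be one of the two differences, and suppose $f\not\equiv0$. It is a root of a fixed monic polynomial with coefficients in $\mathbb C\{t^{1/q},z\}$. Take any sequence of centers tending to the origin. Rescale the boxes to the unit bidisc, and normalize $f$ to have maximum modulus 1 on the half bidisc.

Each nonzero coefficient is a finite sum of distinct monomials times units. After division by constants and passage to a subsequence, the equations for $f$ therefore converge to a nonzero polynomial equation. Let $A$ be its highest nonzero coefficient.

On compact subsets of $\{A\ne0\}$, the roots split into bounded ones and ones tending to infinity. This set is connected and meets the half bidisc, so $f$ is locally bounded on it. By the maximum principle, $f$ is locally bounded on the bidisc. Thus a subsequence has a nonzero limit.

If $f=\sigma_j-\sigma_l$, then $f$ has no zeros, and by Hurwitz's theorem the limit is nonzero at the center. If $f=\sigma_j-\sigma_j^y$, the limit is nonzero at some real point, and at real points $|f|\le C|z|$ before normalization. Both estimates follow by contradiction, with $c$ halved. $\square$

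### 2.2. The rates $W_j$

For $\lambda\ge e^{1/T}$ define

$$\delta=\frac{\log\lambda}{T\lambda},\qquad G_{jl}=\lambda|\sigma_j-\sigma_l|,$$

$$W_j=\lambda\delta+\frac1t+\sum_{y\in\mathcal Y}\min\Big\{\frac{|v_j^y|}{|z_y|},\ (\lambda|v_j^y|)^{1/2}\Big\}.$$

Terms with $v_j^y\equiv0$ are omitted. We have $W_j\ge1/T$ and

$$\lambda|v_j^y|\le W_j\max\{W_j,\lambda|z_y|\}.\tag{2.2}$$

**Lemma 2.2.**

(a) *$W_l\le W_j+C(1+G_{jl})^{1/2}$.*

(b) *$W_j$ and $W_j+G_{jl}$ change by bounded factors when $x$ changes by at most $\delta$.*

(c) *Along a $j$-characteristic, $|\dot W_j|\le CW_j^2$ and $|\dot G_{jl}|\le CW_j(W_j+G_{jl})$.*

**Proof.** The minimum in $W_j$ is subadditive in $v$, and $|v_l^y-v_j^y|\le G_{jl}/\lambda+C|z_y|$. This proves (a).

The minimum equals $|v|/\max\{|z|,(|v|/\lambda)^{1/2}\}$. Either it is at most $\lambda\delta$ for every $z$, or its denominator is always at least $\delta$. This proves (b). Logarithmic differentiation of the same expression gives the bound for $\dot W_j$.

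For a nearest curve, Lemma 2.1 and Cauchy's estimates give both

$$|\dot G_{jl}|\le CG_{jl}\Big(\frac1t+\frac{|v_j^y|}{|z|}\Big)\qquad\text{and}\qquad |\dot G_{jl}|\le C\,\frac{G_{jl}+\lambda|z|}{t}+C\lambda|v_j^y|.$$

Use the first if $\lambda|z|>W_j$ and the second otherwise, together with (2.2). $\square$

### 2.3. The weights

**Lemma 2.3.** *For $\lambda^{-3}\le t\le2T$ there are functions $\phi_j(t,x)$ such that*

(a) *$|\phi_j|\le C\log\lambda$ and $|\partial_x\phi_j|\le C/\delta$;*

(b) *$\dot\phi_j\ge cW_j$ along $j$-characteristics;*

(c) *$|\phi_j-\phi_l|\le C+C\log(1+TG_{jl}/W_j)$.*

**Proof.** Let $\bar v_j^y$ be the leading monomial of $v_j^y$. Fix $\theta_0>0$ with $4\theta_0\le1+e$ for the exponent $e$ of each nonzero $\bar v_j^y$. Let $\psi$ be smooth and nondecreasing, equal to $-1$ on $(-\infty,\theta_0]$ and to $1$ on $[2\theta_0,\infty)$. With $C_1$ large, set

$$\phi_j=\lambda\delta t+C_1\log t+\sum_{y}\psi\Big(\frac{t\,\bar v_j^y}{z_y}\Big)\log\Big(1+\frac{|z_y|}{\delta}\Big).$$

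Part (a) follows directly.

For (b), fix $y$, drop the indices, and put $\theta=t\bar v/z$. On the support of $\psi'$, for small $T$,

$$t\dot\theta/\theta=1+e-\theta v/\bar v+O(t)>0.$$

So differentiating $\psi$ gives a nonnegative term. Differentiating the logarithm gives $|v|/(|z|+\delta)+O(1)$, unless $0<\theta<2\theta_0$. In that range $|v|/|z|\le C/t$. Each summand therefore has derivative at least $|v|/(|z|+\delta)-C/t$. Part (b) follows because

$$\min\{|v|/|z|,(\lambda|v|)^{1/2}\}\le\lambda\delta+2|v|/(|z|+\delta).$$

For (c), we need only consider curves $y$ with $|z_y|\ge\delta$ for which the two values of $\psi$ differ. Put $V=|v_j^y|+|v_l^y|$. Then $|z_y|\le CtV$, and the two leading monomials differ. Consequently

$$G_{jl}\ge c\lambda V\ge c'\lambda|z_y|/t.$$

For any $\tilde y\in\mathcal Y$, applying (2.1) to $y-\tilde y$ gives $|v_j^{\tilde y}|\le CV+C|z_{\tilde y}|/t$. Hence $W_j\le C(\lambda\delta+1/t+G_{jl}^{1/2})$. Since $\lambda\delta\ge1/T$ and $t\le2T$, we obtain

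$$TG_{jl}/W_j\ge c\,(|z_y|/\delta)^{1/2}.$$

This proves (c). $\square$

### 2.4. Frames

Let $y$ be nearest to $(t,x)$. The **basic $j$-frame** at $(t,x)$ is the following function $\beta_j$ of time.

- Type I. If $\lambda|z_y|\le W_j$, then $\beta_j=\sigma_j^y$.
- Type II. If $\lambda|z_y|>W_j$, then $\beta_j$ is the velocity of the $j$-characteristic through $(t,x)$.

In type II, (2.2) gives $|v_j^y|\le W_j|z_y|$. The characteristic therefore stays in the box of Lemma 2.1 for complex times $|t'-t|\le c/W_j$. In both types $\beta_j$ is holomorphic on this disc, and there

$$|\beta_j-\sigma_j^y|\le C|z_y|.\tag{2.3}$$

A smooth real function $\beta$ is a **$j$-frame** at $(t,x)$ if $\lambda|\partial^k(\beta-\beta_j)(t)|\le C_kW_j^{k+1}$ for all $k\ge0$. In particular $\lambda|\beta(t)-\sigma_j(t,x)|\le CW_j$. The constants $C_k$ will depend only on $P$.

**Lemma 2.4.** (a) *Let $\beta$ be a $j$-frame at $(t,x)$ and $\tilde\beta$ an $l$-frame at $(t,\tilde x)$, with $|x-\tilde x|\le\delta$. Then*

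$$\lambda|\partial^k(\beta-\tilde\beta)(t)|\le C_k(W_j+G_{jl})(W_j+W_l)^k.$$

(b) *Along each $j$-characteristic there is one smooth function that is a $j$-frame at every point.*

**Proof.** For (a) it suffices to consider basic frames and to prove $\lambda|\beta-\tilde\beta|\le C(W_j+G_{jl})$ on the disc of radius $c/(W_j+W_l)$. Let $z$ be the distance from $x$ to a nearest curve, and let $C'$ be large.

Suppose $\lambda z\le C'(W_j+W_l)$. By (2.3), the frames are within $C(z+\delta)$ of $\sigma_j^y$ and $\sigma_l^{\tilde y}$. The difference of these is a Puiseux series, bounded at time $t$ by $G_{jl}/\lambda+C(z+\delta)$. Now use (2.1) and Lemma 2.2(a).

Otherwise both frames have type II, and both characteristics stay in the same half box. There $\partial_z\sigma_l$ is bounded and $|\sigma_j-\sigma_l|\le CG_{jl}/\lambda$. Gronwall's inequality bounds the difference of velocities by $C(G_{jl}/\lambda+\delta)$.

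For (b), compare the basic frames at two points of the characteristic at time distance at most $c/W_j$. If both have type II, they coincide. If one has type I, (2.2) gives $\lambda z\le CW_j$ at both points, and the first argument above applies. Glue the frames by a partition of unity at scale $c/W_j$, which exists by Lemma 2.2(c). $\square$

## 3. Condition (L) and operator bounds

### 3.1. Arcs

We use standard facts about globally subanalytic sets and functions [7]. This class contains the semialgebraic functions and the restrictions of analytic functions to compact boxes. It is closed under first order definitions, including maxima and derivatives.

An **arc** is a curve whose coordinates are convergent Puiseux series in $\varepsilon\to0^+$, with negative powers allowed. An unbounded nonnegative function in the class tends to infinity along some arc. Along an arc, every function in the class is zero or asymptotic to $c\varepsilon^e$ with $e$ rational.

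Suppose that $I=[t_0-r,t_0+r]$ and a polynomial $\gamma$ of bounded degree vary along an arc, with the graph staying near the origin. In the coordinates $t=t_0+r\theta$, $x=\gamma(t)+z$,

$$r^mP=\sum\tilde c_{ab}(\theta,z)D_\theta^aD_z^b,\qquad \tilde c_{ab}=r^{m-a}c_{ab}.\tag{3.1}$$

The polynomial $\tilde\gamma(\theta)=\gamma(t_0+r\theta)$ has bounded coefficients, and $rD_t=D_\theta-\tilde\gamma'D_z$. So $\tilde c_{ab}$ is holomorphic in $(\varepsilon^{1/q},\theta,z)$ near $\{0\}\times[-1,1]\times\{0\}$. If $r'\to0$ along the arc, then either $\tilde c_{ab}\equiv0$ or

$$\tilde c_{ab}(\theta,r'\zeta)=\varepsilon^e\big(c^0(\theta,\zeta)+o(1)\big),\qquad c^0\not\equiv0,\tag{3.2}$$

uniformly on a complex neighborhood of $[-1,1]^2$.

### 3.2. The Levi condition in a frame

**Proposition 3.1.** *Assume (L). Write $P$ in the form (1.2), where $\beta$ is a $j$-frame at $(t,x)$. At this point, for $0<\xi\le\lambda$,*

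$$|Z^kD_x^nc_{ab}|\,W_j^a\xi^b\le C_{kn}W_j^k\Big(1+\frac\lambda{W_j}\Big)^n\prod_l\big(W_j+\xi|\sigma_j-\sigma_l|\big).\tag{3.3}$$

**Proof.** Changing the $j$-frame adds $e(t)D_x$ to $Z$, with $\lambda|\partial^ke|\le CW_j^{k+1}$. By Leibniz' rule it suffices to treat basic frames.

Replace $W_j$ by a free parameter $W\ge1/t$ subject to (2.2), and let $\lambda\ge1$ be free as well. Only these constraints were used to construct the basic frame. The derivatives of $\beta$ at $t$ are $\partial^k\sigma_j^y$ or $(\partial_t+\sigma_j\partial_x)^k\sigma_j$. Hence the ratio of the two sides of (3.3) is globally subanalytic in $(t,x,W,\lambda,\xi)$. If it is unbounded, it exceeds $\varepsilon^{-\kappa}$ along an arc, for some $\kappa>0$.

Let $\Gamma$ be the curve through $(t,x)$ with velocity $\beta$. For real $|t'-t|\le c/W$,

$$|\sigma_l(t',\Gamma(t'))-\beta(t')|\le C\big(|\sigma_j-\sigma_l|(t,x)+W/\lambda\big).$$

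In type II this is Lemma 2.1. In type I it follows from (2.1), since $\Gamma$ stays within $CW/\lambda$ of $y$ by (2.2).

For small rational $\kappa'>0$ put

$$r=\varepsilon^{\kappa'}/W,\qquad r'=\varepsilon^{\kappa'}\min\{1,W/\lambda\},\qquad I=[t-r,t+r].$$

Let $\gamma$ be the Taylor polynomial of $\Gamma$ at $t$, of a large fixed degree $n_0>m+k$. Then $|\gamma'-\beta|\le C\varepsilon^{n_0\kappa'}\le r'$ on $I$.

Apply (L) to the curves $\gamma+r'\zeta$, $|\zeta|\le1$. On their union, $|c_{ab}|W^a\xi^b$ is at most $C\varepsilon^{-m\kappa'}$ times the product in (3.3). By (3.2), the same bound holds at the center with $c_{ab}$ replaced by $(rZ)^k(r'D_x)^nc_{ab}$.

Since $\gamma$ and $\Gamma$ have the same jet of order $n_0$, the ratio is $O(\varepsilon^{-(m+k+n)\kappa'})$. This is a contradiction when $\kappa'$ is small. $\square$

### 3.3. Norms and three lemmas

An **operator at a point** is a functional $u\mapsto Ru(t,x)$, where $R$ is a differential operator. We identify it with the constant coefficient operator giving the same functional. Write $R=\sum c_{ab}Z^aD_x^b$ at the point, using a $j$-frame, and put

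$$\|R\|_j=\sum|c_{ab}|W_j^a\lambda^b,\qquad F_j=\prod_l(W_j+G_{jl}).$$

We will use the following product estimate. Let $L_h=Z+e_h(t)D_x$, where $\lambda|\partial^ke_h|\le C\mu_hr_h^k$ for $k\geq0$, $r_h\le C\mu_h$, and $r_1\ge\dots\ge r_n\ge W_j$. Then

$$\|L_1\cdots L_n\|_j\le C\mu_1\cdots\mu_n.\tag{3.4}$$

Indeed, the $Z$ in $L_h$ either passes to the right or differentiates a later coefficient. In both cases it costs at most $r_h$.

By (3.4) and Lemma 2.4, $\|R\|_j$ changes by a bounded factor if we change the $j$-frame or move $x$ by at most $\delta$. Proposition 3.1 gives

$$\|R\circ P\|_j\le C\|R\|_jF_j.\tag{3.5}$$

For a homogeneous polynomial $S(\tau,\xi)$ put

$$|S|_j=\max\{|S(\tau,\lambda)|:\ \tau\in\mathbb C,\ |\tau+\lambda\sigma_j|\le W_j\}.$$

In bounded degree this norm is multiplicative up to constants. In particular $|p|_j$ is comparable to $F_j$. If $S$ is the principal symbol of $R$, then $|S|_j\le C\|R\|_j$. The first lemma is a converse that holds for all $j$ at once.

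**Lemma 3.2.** *Every homogeneous $S$ is the principal symbol of an operator $\hat S$ at the point such that $\|\hat S\|_j\le C|S|_j$ for all $j$.*

**Proof.** Factor $S=c\,\xi^a\prod_h(\tau+\zeta_h\xi)$. Put $\mu_{hj}=W_j+\lambda|\zeta_h-\sigma_j|$, which is the norm $|\tau+\zeta_h\xi|_j$. Choose $l=l(h)$ to minimize $\mu_{hl}$, and set

$$L_h=D_t+\big(\beta_l(\cdot)-\beta_l(t)+\zeta_h\big)D_x .$$

Order the factors by decreasing $W_{l(h)}$, and let $\hat S=cD_x^a\prod L_h$. For each $j$ we have $W_j+W_l+G_{jl}\le2\mu_{hj}$. So Lemma 2.4 allows us to apply (3.4) with $\mu_h=\mu_{hj}$ and $r_h=W_j+W_{l(h)}$. $\square$

The second lemma is a uniform version of the classical energy estimate by products of first order factors.

**Lemma 3.3.** *Let $\kappa_1,\dots,\kappa_n$ be smooth real functions of $t$, and put $X_j=D_t+\kappa_j$. Let $Q$ be a monic ordinary differential operator of order $n$, written $Q=\sum_kq_{jk}X_j^k$ for each $j$. Suppose that $W>0$ is locally Lipschitz and that, for $k\le n$,*

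$$|\dot W|\le AW^2,\qquad |\partial^k(\kappa_j-\kappa_l)|\le A(W+|\kappa_j-\kappa_l|)W^k,$$

$$|q_{jk}|W^k\le A\prod_l(W+|\kappa_j-\kappa_l|).$$

*For a solution of $QU=0$, let $E=\sum_JW^{-|J|}|X_JU|$. Here $X_J$ runs over the ordered products of fewer than $n$ of the $X_j$ with distinct indices, including the empty product. Then $|\dot E|\le C(n,A)WE$.*

**Proof.** Since $\kappa_j$ is real, the derivative of $|X_JU|$ is bounded in modulus by $|X_jX_JU|$. Choose $j\notin J$. Only the case $|J|=n-1$ needs an argument. Then $R=X_jX_J-Q$ has order less than $n$. By Leibniz' rule it satisfies the coefficient bounds assumed for $Q$, with a larger constant. We must show $|RU|\le CW^nE$.

Fix a time and a large number $K$. Let $\mu$ be the value of $KW$ at that time, and put

$$Y_l=X_l+il\mu,\qquad B_k=\prod_{l\ne k}Y_l,\qquad H_j=\prod_{l\ne j}(\mu+|\kappa_l-\kappa_j|).$$

Let $e_j$ solve $Y_je_j=0$ and equal 1 at that time. There,

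$$B_ke_j=\prod_{l\ne k}\big(\kappa_l-\kappa_j+i(l-j)\mu\big)+O(H_j/K).$$

The product vanishes for $k\ne j$ and has modulus comparable to $H_j$ for $k=j$. For $K=K(n,A)$ large, the matrix $(B_ke_j/H_j)$ therefore has a bounded inverse. Thus $R=\sum r_kB_k$ at that time, with

$$|r_k|\le C\max_j|Re_j|/H_j\le CW.$$

Finally $|B_kU|\le CW^{n-1}E$. $\square$

**Lemma 3.4.** *Let $g$ be holomorphic in $|\zeta|<r$, with $|g|\le e^B$ and $B\geq0$.*

(a) *If $|g|\le1$ on $(-r,r)$, then $\log|g(\zeta)|\le CB|\zeta|/r$.*

(b) *If $|g|\le1$ on $[0,r)$, then $\log|g(\zeta)|\le CB(|\zeta|/r)^{1/2}$.*

**Proof.** Apply the two constants theorem in the half discs and in the slit disc. $\square$

## 4. The a priori estimate

Put $\eta=T^{1/2}$ and $\Omega=[\lambda^{-2},T]\times[-\rho,\rho]$.

**Proposition 4.1.** *Assume (L), and fix $A>0$. There is an integer $\nu$ with the following property. Let $T\le1/\nu$ and $\lambda\ge e^{1/T}$, and let $J\subset[\lambda^{-2},T]$ be an interval of length $\lambda^{-2}$. Suppose that $u$ is holomorphic in $|t|<3T$, $|x|<2\rho$, with*

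$$Pu=0,\qquad |e^{-i\lambda x}u|\le e^{A\eta\lambda}.$$

*Suppose also that $|u|\le1$ within complex distance $\lambda^{-2}$ of the real sets*

$$J\times[-\rho,\rho]\qquad\text{and}\qquad[0,T]\times\{\rho/2\le|x|\le\rho\}.$$

*Then $|u|\le\lambda^\nu$ on $\Omega$.*

**Proof. Step I. The weighted maximum.** Take $\chi(t)$ equal to 0 below $J$ and to 1 above $J$, with $|\chi^{(k)}|\le C_k\lambda^{2k}$. We estimate $\chi u$ using the weights $w_j=e^{M\phi_j}$. The estimate of $(1-\chi)u$ is the same, with weights $e^{-M\phi_j}$ and with characteristics followed forward instead of backward.

Write $u$ for $\chi u$. Then $u=0$ for $t\le\lambda^{-2}$, and each derivative of $Pu$ is bounded by a power of $\lambda$.

The number $M$ will be fixed in Step III, depending only on $P$. Constants denoted $C_0,c_0$ depend only on $P$. Other constants may depend on $M$ and on the sequence chosen below. By Lemma 2.3(c), for some $M'$,

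$$w_l\le C(1+TV_{jl})^{M'}w_j,\qquad V_{jl}=G_{jl}/W_j.\tag{4.1}$$

For an integer $N=N(M)$ fixed in Step II, define

$$\mathcal N(R)=\max_jw_j\|R\|_j,\qquad \mathcal M=\sup_{(t,x)\in\Omega}\ \sup_{\operatorname{ord}R\le N}\frac{|Ru(t,x)|}{\mathcal N(R)}.$$

Up to factors $\lambda^{\pm C}$, $\mathcal N(R)$ is the size of the largest coefficient of $R$. If the proposition fails, there is therefore a sequence with $T\to0$ along which $\mathcal M$ exceeds every fixed power of $\lambda$.

Consider a sequence of operators $R$ at points with $|x|\le3\rho/4$. Call it **bounded** if it has order at most $N$ and $\mathcal N(R)=O(1)$. Call it **null** if $Ru=o(\mathcal M)$. Three rules hold.

- (N1) If $R$ has order at most $N$ and $\mathcal N(R)\to0$, then $R$ is null.
- (N2) If $S$ has bounded order and coefficients $O(\lambda^C)$, then $S\circ P$ is null.
- (N3) If $R$ is bounded, then $(D_x/\lambda-1)R$ is null.

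Only (N3) needs proof. Let $g(\zeta)=e^{-i\lambda\zeta}Ru(t,x+\zeta)/\mathcal M$. For $|\zeta|<\rho/4$ we have $|g|\le e^{C\eta\lambda}$, and $|g|\le\lambda^C$ at real points. For real $|\zeta|\le\delta$ we have $|g|\le C$, since the norms and weights change only by bounded factors there.

As $\log\lambda\le\eta\lambda\delta$, Lemma 3.4(a) gives $|g|\le e^{C\eta\lambda\delta}$ for complex $|\zeta|\le\delta$. A second application gives $|g|\le Ce^{C\eta\lambda|\zeta|}$ there. Hence $|g'(0)|\le C\eta\lambda$, and (N3) follows because $\eta\to0$.

There are points and operators with $\mathcal N(R)=1$ and $|Ru|\ge\mathcal M/2$. By the hypothesis on $u$, these points satisfy $|x|\le\rho/2$. We will show that at these points every bounded sequence is null, which is a contradiction. We pass to subsequences freely.

**Step II. Clusters and filters.** We may assume that each $V_{jl}$ converges in $[0,\infty]$. Call $l$ **near** $j$ if the limit is finite, and **far** from $j$ otherwise. For near indices, Lemma 2.2(a) gives $W_l/W_j\to1$. So nearness is an equivalence relation, and we call its classes **clusters**. Within a cluster the norms are comparable, and so are the weights.

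Fix $j$. Let $\beta$ be the frame of Lemma 2.4(b) along the $j$-characteristic through the point, and let $Z$ be the corresponding field. List the far indices $l_1,l_2,\dots$ by increasing $G_{jl}$. Given an integer $K\ge m$, choose integers $n_1,\dots,n_m$ with

$$n_h/4\ge n_1+\dots+n_{h-1}+K+M'+1,$$

and let $d=d(K)=n_1+\dots+n_m$. Define the **filter**

$$\Theta=\Big(\frac{D_x}\lambda\Big)^{d'}\prod_h\Big(\frac{D_x}\lambda+\frac{Z}{\lambda(\sigma_{l_h}-\sigma_j)}\Big)^{n_h}.$$

The product runs over the far indices. The roots are frozen at the point, and $d'$ is chosen so that the order is $d$.

For $l$ near $j$ and $k\le K$,

$$\big\|\big(\Theta-(D_x/\lambda)^d\big)(Z/W_j)^k\big\|_l\to0.\tag{4.2}$$

For $l$ far from $j$ and $k\le K$, we claim that

$$\|\Theta(Z/W_j)^k\|_l\le CV^{k-K-M'-1},\qquad V=V_{jl}.\tag{4.3}$$

Put $\mu=W_jV^{3/4}$. Lemma 2.2(a) gives $W_l\le CW_jV^{1/2}$. Hence Lemma 2.4 gives $\lambda|\partial^a(\beta-\beta_l)|\le C\mu^{a+1}$ for $a\ge1$.

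Apply (3.4) in the $l$-frame, with all $r_h=\mu$. Each $Z/W_j$ costs $CV$. A factor of $\Theta$ belonging to an index $l'$ costs $C(G_{ll'}+\mu)/G_{jl'}$. This is $CV^{-1/4}$ for $l'=l$, at most $C$ for later indices, and at most $CV$ for earlier ones. The choice of the $n_h$ now gives (4.3).

We fix

$$N_0=d(m)+m,\qquad K=N_0+1,\qquad N=d(K)+K.$$

**Step III. A limiting ordinary differential equation.** We prove that

$$w_j^{-1}\Theta(Z/W_j)^k\ \text{ is null for }k<K.\tag{4.4}$$

Let $t_*,W_*,w_*$ be the values of $t,W_j,w_j$ at the point. Follow the $j$-characteristic $\gamma$ backward, and put

$$\theta=W_*(t-t_*),\qquad L=\int_t^{t_*}W_j\,dt'.$$

While $L$ is bounded, the elapsed time is $o(T)$ and $t$ changes by a bounded factor. So the curve stays in a region where $|Ru|\le\mathcal M\mathcal N(R)$ and the three rules hold uniformly.

By Lemma 2.2(c), $W_j$ and $1+V_{jl}$ change by factors at most $e^{C_0L}$. Thus the near and far indices stay the same, and the ordering of the far ones persists up to constants. Define $\Theta$ at each point of $\gamma$ with the same exponents. Then (4.2) and (4.3) hold uniformly for bounded $L$. Also $W_j/W_*$ converges to a function $W(\theta)$, on an interval on which $L$ takes every value in $[0,\infty)$.

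Let $\varphi$ be a real primitive of $\lambda(\gamma'-\beta)$, and define

$$U_k(\theta)=\frac{e^{-i\varphi(t)}}{\mathcal M\,w_*W_*^k}\,(\Theta Z^ku)(t,\gamma(t)),\qquad k\le K.$$

These functions are locally bounded, by (4.1)–(4.3). Differentiating $U_k$ produces $U_{k+1}$ and two errors.

The first error contains $(\gamma'-\beta)(D_x-\lambda)\Theta Z^ku$. It tends to zero by (N3), since $\lambda|\gamma'-\beta|\le CW_j$.

The second comes from the frozen roots. By Lemma 2.2(c), it replaces one factor of $\Theta$ by $O(1)Z/G_{jl'}$. The result tends to zero in the near norms, and (4.3) deteriorates by at most $V^{1/4}$. So this error tends to zero by (4.1) and (N1).

Thus $D_\theta U_k=U_{k+1}+o(1)$ locally uniformly for $k<K$. By Ascoli's theorem, $U_k\to D_\theta^kU$ for $k<K$ and some function $U$.

For near indices $TV_{jl}\to0$. So (4.1) and Lemma 2.3(b) give, in the limit,

$$|D_\theta^kU|\le Ce^{(C_0-c_0M)L},\qquad k<m,\tag{4.5}$$

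with $C$ independent of $L$. This is where the factor $T$ in (4.1) is needed.

Next we find the equation for $U$. Write $P=\sum c_{ab}Z^aD_x^b$. Then

$$\mathcal N\Big(\Theta\circ P-\sum c_{ab}D_x^b\Theta Z^a\Big)=o(w_jF_j).$$

In the near norms this follows from (3.3), because each derivative from $\Theta$ that falls on a coefficient gains a factor tending to zero. In the far norms each term is small separately, by (3.5), (4.1), (4.3) and $F_l\le CV_{jl}^mF_j$.

Let $n$ be the size of the cluster, and let $H=\prod_{l\text{ far}}\lambda(\sigma_l-\sigma_j)$. The three rules give

$$\sum_{a,b}\frac{c_{ab}\lambda^bW_*^{a-n}}{H}\,U_a\to0.\tag{4.6}$$

By (3.3) and Lemma 2.2(c), these coefficients are locally bounded and equicontinuous. If there are far indices, use (3.3) with $\xi=\lambda/\min_{l\text{ far}}V_{jl}$. It shows that the coefficients with $b<m-n$ tend to zero.

The remaining terms have $a\le n$, and $a=n$ only for $b=m-n$. The number $c_{n,m-n}\lambda^{m-n}$ is the elementary symmetric function of degree $m-n$ of the $\lambda(\sigma_l-\beta)$, so it equals $H(1+o(1))$. The limit of (4.6) is therefore a monic equation $QU=0$ of order $n$.

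For each near $l$, the $l$-characteristic through the initial point stays within $O(1/\lambda)=o(\delta)$ of $\gamma$ while $L$ is bounded. Its frame $\beta_l$ from Lemma 2.4(b) is thus an $l$-frame along $\gamma$, with constants depending only on $P$. Put

$$\kappa_l=\lim\lambda(\beta_l-\beta)/W_*.$$

Expanding $P$ in this frame and setting $D_x=\lambda$ gives, in the limit, the expansion of $Q$ in powers of $D_\theta+\kappa_l$. For far $h$ we have $(W_l+G_{lh})/G_{jh}\to1$. For near $h$, the limit of $(W_l+G_{lh})/W_*$ is comparable to $W+|\kappa_l-\kappa_h|$, with constants depending only on $P$.

Hence Lemmas 2.2 and 2.4 and estimate (3.3) give the hypotheses of Lemma 3.3, with a constant depending only on $P$. With (4.5), that lemma yields

$$E(0)\le e^{C_0L}E(\theta)\le Ce^{(C_0'-c_0M)L},$$

where $C_0'$ also depends only on $P$. Fix $M>C_0'/c_0$ and let $L\to\infty$. Then $E(0)=0$, so $U=0$. This proves (4.4).

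**Step IV. Bounded operators of order at most $N_0$ are null.** Choose an index $j$ in each cluster $\mathcal C$. Write $R=\sum r_{ab}Z^aD_x^b$ in its frame, and set

$$R_{\mathcal C}=\sum r_{ab}D_x^b\,\Theta Z^a.$$

By (4.4) and (N3), $R_{\mathcal C}$ is null. By (4.1)–(4.3),

$$\mathcal N\Big((D_x/\lambda)^dR-\sum_{\mathcal C}R_{\mathcal C}\Big)\to0.$$

So $R$ is null, by (N1) and (N3).

**Step V. Reduction of the order.** Let $R$ be bounded of order $k$, with $N_0<k\le N$, and let $S$ be its principal symbol. Set $\xi=\lambda$, so that symbols become polynomials in $\tau$.

For each cluster put $p_{\mathcal C}=\prod_{l\in\mathcal C}(\tau+\lambda\sigma_l)$. Let $\pi_{\mathcal C}$ be the principal symbol of its filter, constructed with $m$ in place of $K$. In the variable $(\tau+\lambda\sigma_j)/W_j$ the roots of $p_{\mathcal C}$ are bounded. Taking remainders modulo $p_{\mathcal C}$ is therefore a bounded operation for $|\cdot|_j$.

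Consider families $(q_{\mathcal C})$ with $\deg q_{\mathcal C}<\deg p_{\mathcal C}$, normed by $\max_{\mathcal C}w_j|q_{\mathcal C}|_j$. Map such a family to the remainders of $S''=\sum q_{\mathcal C}\pi_{\mathcal C}$ modulo each $p_{\mathcal C}$. By (4.1)–(4.3), this map is the identity plus $o(1)$.

We can thus choose a bounded family for which $S''$ has the same remainders as $S$. Then

$$S=S'p+S'',\qquad \deg S''\le N_0,$$

and for every $l$,

$$w_l|S''|_l\le C,\qquad w_lF_l|S'|_l\le C.$$

The last bound uses the multiplicativity of $|\cdot|_l$. Homogenize $S'$ to degree $k-m$ and $S''$ to degree $N_0$, and apply Lemma 3.2. By (3.5),

$$R-\hat S'\circ P-(D_x/\lambda)^{k-N_0}\hat S''$$

is bounded, and it has order at most $k-1$. The two subtracted operators are null by (N2), (N3) and Step IV. By induction on $k$, every bounded sequence is null. This is the required contradiction. $\square$

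## 5. Theorem 1.1, examples and proof

In the examples, $\|\cdot\|$ denotes the maximum along $\gamma$ over $I$.

**Example 5.1.** Let $P=D_t^2-a(t,x)D_x^2+b(t,x)D_x$, with $a\ge0$. Then $c_{01}=b+i\gamma''$, and (L) reads

$$|I|\,\|b+i\gamma''\|\le C_n\big(\|\gamma'\|+\|\sqrt a\|\big).$$

By Markov's inequality and the Lipschitz continuity of $b$ and $\sqrt a$, constant curves suffice. Nishitani's criterion [16] thus takes the form

$$|I|\max_I|b(\cdot,x)|\le C\max_I\sqrt{a(\cdot,x)}.$$

**Example 5.2.** For $k\ge2$ let

$$P=(D_t+t^kD_x)(D_t-t^kD_x)(D_t+xD_x)+b(t,x)D_x.$$

The product is well posed. By Remark 1.1, the condition on $b$ is

$$|I|^2\|b\|\le C_n\big(\|\gamma'\|+\|t^k\|+\|\gamma\|\big).$$

So $P$ is well posed exactly when $b(t,0)=O(t^{k-2})$.

**Proof of Theorem 1.1.** Clearly (iii) implies (i). Steps I and II prove that (ii) implies (iii). Steps III–V prove that (i) implies (ii).

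**Step I. Localized plane waves.** Apply the Cauchy–Kovalevskaya theorem after a dilation by a small number $r$. For entire data and $f=0$, the solution is holomorphic for $|t-t_0|\le cr$, $|x|\le2\rho$, and

$$|u(t,x)|\le C\sum_k\sup_{|x'-x|\le r}|g_k(x')|.\tag{5.1}$$

Let $|t_0|\le T$. Take one datum equal to $e^{i\lambda x}\chi_\lambda(x)$ and the others zero, where

$$\chi_\lambda(x)=\Big(\frac{\eta\lambda}\pi\Big)^{1/2}\int_{-\rho/4}^{\rho/4}e^{-\eta\lambda(x-y)^2}dy.$$

Use (5.1) with $r=CT$. It gives $|e^{-i\lambda x}u|\le e^{A\eta\lambda}$, with $A$ independent of $T$ and $\lambda$. Within $\lambda^{-2}$ of the real set $\rho/2\le|x|\le\rho$, it gives $|u|\le Ce^{(CT-c\eta)\lambda}\le1$ when $T$ is small. With $r=1/\lambda$, it gives $|u|\le C$ for $|t-t_0|\le c/\lambda$ and $|\operatorname{Im}x|\le1/\lambda$.

Fix $T$ small enough for Proposition 4.1 to apply to $P$ and to its reflections in $t$ and $x$. Suppose for instance that $t_0\ge0$. The proposition gives $|u|\le\lambda^C$ on $\Omega$.

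Apply Lemma 3.4(b) in $t$ and Lemma 3.4(a) in $x$. They extend this polynomial bound to complex $|t|\le4\lambda^{-2}$ and to $x$ within $\lambda^{-2}$ of $[-\rho,\rho]$. We can then apply the proposition in $t<0$ to $\lambda^{-C}u$. Hence $|u|\le\lambda^{C}$ on $[-T,T]\times[-\rho,\rho]$.

**Step II. Superposition.** Let $u_{k,\lambda,t_0}$ be the solution whose only nonzero datum is $g_k=e^{i\lambda x}$. Near $[-\rho/8,\rho/8]$ we have $|1-\chi_\lambda|\le e^{-c\eta\lambda}$. By (5.1), $u_{k,\lambda,t_0}$ differs from the solution of Step I by $O(1)$ for real $|x|\le\rho/8$.

Lemma 3.4(a) and Cauchy's estimates now give

$$|\partial^\alpha u_{k,\lambda,t_0}|\le C_\alpha(1+|\lambda|)^{C+|\alpha|},\qquad |t|\le T/2,\quad|x|\le\rho/16.$$

Negative $\lambda$ is covered by reflection, and bounded $\lambda$ by (5.1). The solution of (1.1) is

$$u=\frac1{2\pi}\sum_k\int\hat g_k(\lambda)u_{k,\lambda,t_0}\,d\lambda+\frac i{2\pi}\int_{t_0}^t\!\int\hat f(t',\lambda)u_{m-1,\lambda,t'}\,d\lambda\,dt'.$$

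Derivatives of order at most $m$ in $t$ are estimated directly, and the others by using the equation. This proves (iii).

**Step III. An estimate implied by (i).** By Holmgren's theorem, solutions are unique in a small lens about the origin. There, the value at a time $t_1>0$ depends only on $f$ in $0\le t\le t_1$, and similarly for $t_1<0$.

The closed graph theorem gives a neighborhood $\omega'$, independent of $s$, such that

$$\sup_{\omega'}|u|\le C_s\|f\|_s,\qquad \|f\|_s=\sup_\alpha\frac{\sup|\partial^\alpha f|}{|\alpha|!^s},\tag{5.2}$$

for $f$ supported in a fixed compact neighborhood of $\overline{\omega'}$. Suppose that (L) fails in a neighborhood $\omega''\Subset\omega'$. Then it fails along an arc, for curves of some fixed degree.

**Step IV. A nonhyperbolic limit.** In the notation (3.1), put

$$\mu_{abl}=\max_{|\theta|\le1}|\partial_z^l\tilde c_{ab}(\theta,0)|,\qquad \Pi(\Lambda)=\sum_b\mu_{m-b,b,0}\Lambda^b\ge1.$$

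The $\mu_{abl}$ are bounded. Failure of (L) means that $\mu_{ab0}\Lambda^b/\Pi(\Lambda)\to\infty$ for some $a+b<m$ and $\Lambda=\varepsilon^{-e_0}$. Necessarily $b\ge1$ and $e_0>0$.

For $a+b<m$, $l<b$, $\mu_{abl}\not\equiv0$ and $\Lambda=\varepsilon^{-e}$, define $f_{abl}(e)$ by

$$\big(\mu_{abl}\Lambda^{b-l}/\Pi(\Lambda)\big)^{1/(m-a-b+l/2)}\asymp\varepsilon^{-f_{abl}(e)}.$$

These functions are piecewise linear. Their largest value $f_*$ on $[0,e_0]$ is positive. Let $e$ be the *smallest* point at which it is attained. Then $e>0$. Fix $\Lambda=\varepsilon^{-e}$ and $h=\varepsilon^{f_*/2}$, and put $z=h\zeta/\Lambda$. Then

$$\frac{h^{2m}r^m}{\Pi(\Lambda)}P=\sum q_{ab}\,(h^2D_\theta)^a(hD_\zeta)^b,\qquad q_{ab}=\frac{h^{2(m-a-b)}\Lambda^b}{\Pi(\Lambda)}\,\tilde c_{ab}\Big(\theta,\frac{h\zeta}\Lambda\Big).\tag{5.3}$$

For $a+b<m$, the Taylor terms of $q_{ab}$ of degree $l<b$ in $\zeta$ are bounded. At least one of them has a nonzero limit, and the Taylor remainders tend to zero.

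The principal part is $\Pi(\Lambda)^{-1}\prod(\tau+r\Lambda(\sigma_j-\gamma')\xi)$. Since the roots are Lipschitz, its coefficients differ by $O(h)$ from their values at $\zeta=0$.

By (3.2), the symbol $q=\sum q_{ab}\tau^a\xi^b$ converges on a complex neighborhood of $[-1,1]^2$ to $Q=Q_0+Q_1$. Here $Q_0\not\equiv0$ is homogeneous of degree $m$ and independent of $\zeta$, while $Q_1\not\equiv0$ has degree less than $m$.

Let $b_0$ be the lowest power of $\xi$ in $Q_0$. The left derivative of $f_{abl}$ at $e$ has the sign of $b-l-b_0$. By the minimality of $e$, every monomial of $Q_1$ has $b>b_0$.

Choose a real interior point $(\theta_0,\zeta_0)$ where $Q_1\neq0$ and where the coefficient of $\tau^{m-b_0}\xi^{b_0}$ is nonzero. We can also arrange that $t_0+r\theta$ has a fixed sign for $\theta$ near $\theta_0$ and small $\varepsilon$. We treat the positive sign; the other case is symmetric.

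At this point, the $m-b_0$ roots $\tau$ of $\xi^{-b_0}Q$ tend to zero with $\xi$. They are not all $O(\xi)$, since $Q_1\ne0$. So some root behaves like $c\xi^\kappa$ with $0<\kappa<1$. Each half turn of $\xi$ about zero rotates this leading term by $\pi\kappa<\pi$. Hence for some real $\xi$, now fixed, $Q$ has a root $\tau_0$ with $\operatorname{Im}\tau_0<0$.

**Step V. A growing solution.** We use a contour integral of Calderón's type, which allows $\tau_0$ to be multiple. Let $\Gamma$ be a small circle about $\tau_0$ in the lower half plane. Take $\chi\in\mathcal G_0^2$ equal to 1 at $(\theta_0,\zeta_0)$, with support so small that $Q\ne0$ on $\operatorname{supp}\chi\times\Gamma$. Put $g(\tau)=\partial_\tau Q(\theta_0,\zeta_0,\tau,\xi)$.

Conjugation by $\Psi=\exp\big(i\tau(\theta-\theta_0)/h^2+i\xi\zeta/h\big)$ turns (5.3) into $q+\mathcal E$. Here $\mathcal E$ is a combination of the $(hD)^\alpha$, $1\le|\alpha|\le m$, with uniformly bounded holomorphic coefficients.

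The algebra norms $|v|_\varrho=\sum_\alpha\varrho^{|\alpha|}\sup|\partial^\alpha v|/\alpha!^2$ satisfy

$$|\partial v|_{\varrho'}\le C(\varrho-\varrho')^{-2}|v|_\varrho,\qquad \varrho_0/2\le\varrho'<\varrho\le\varrho_0.$$

Fix $\varrho_0$ small, and take $n=\lfloor ch^{-1/2}\rfloor$ with $c$ small. When $\varrho$ decreases by $\varrho_0/(2n)$, the operator $\mathcal Eq^{-1}$ has norm at most $1/2$. Thus

$$\mathcal A=q^{-1}\sum_{k<n}(-\mathcal Eq^{-1})^k(\chi g)$$

satisfies $|(q+\mathcal E)\mathcal A-\chi g|_{\varrho_0/2}\le C2^{-n}$. Moreover $\mathcal A\to\chi g/Q$ uniformly.

Set $u=\oint_\Gamma\Psi\mathcal A\,d\tau$. It has compact support in $\omega'\cap\{t>0\}$. By the argument principle, $\lim|u(\theta_0,\zeta_0)|\ge2\pi$. On the other hand $\oint_\Gamma\Psi\chi g\,d\tau=0$, and $\Psi$ is bounded for $\theta\le\theta_0+h^2$.

Take $\chi_1\in\mathcal G^2$ equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$, and let $f=\chi_1((\theta-\theta_0)/h^2)Pu$. All the scale factors are comparable to powers of $\varepsilon$. So for some $B$,

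$$|\partial_{t,x}^\alpha f|\le2^{-n}\varepsilon^{-B(1+|\alpha|)}|\alpha|!^2.$$

For $s>2$ it follows that

$$\|f\|_s\le2^{-n}\varepsilon^{-B}\exp\big((s-2)\varepsilon^{-B/(s-2)}\big).$$

Since $n$ grows like a positive power of $1/\varepsilon$, this tends to zero when $s$ is large. The solution with right side $f$ agrees with $u$ for $\theta\le\theta_0$, which contradicts (5.2). The proof of Theorem 1.1 is complete. $\square$

## 6. Theorem 1.2, example and proof

**Example 6.1.** Let $P=D_t^2-a(t,D_x)+b(t,D_x)$, where $a\ge0$ is quadratic and $b$ is linear in $\xi$. As in Example 5.1, the necessary and sufficient condition in every dimension is

$$|I|\max_I|b(\cdot,\xi)|\le C\max_I\sqrt{a(\cdot,\xi)},\qquad I\subset[0,T],\quad\xi\in\mathbb R^d.$$

**Proof of Theorem 1.2. Step I. Necessity.** By the closed graph theorem, well posedness bounds $u$ on a compact set by finitely many derivatives of $f$ on a larger one. Applied to functions of $(t,\vartheta\cdot x)$, this gives (5.2) on $[0,T]\times[-2,2]$ for $P_\vartheta$, uniformly in $\vartheta$. Steps IV and V of Section 5 then apply, with $\vartheta$ as an additional coordinate of the arc.

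**Step II. Sufficiency.** Let $\sigma_j(t)$ be the speeds of $P_\vartheta$, and define $\Delta$ as in Section 2.1. As $\vartheta$ varies, the coefficients of $\prod(X-\sigma_j+\sigma_l)$ lie in a fixed finite dimensional space of holomorphic functions. By compactness, each nonzero member of this space is, near $[0,T]$, a polynomial of bounded degree times a function whose modulus is uniformly bounded above and below.

Let $\Sigma$ consist of $0$, $T$, and the zeros of $\Delta$ in a fixed complex neighborhood of $[0,T]$. Its cardinality is bounded. Put $W(t)=1/\operatorname{dist}(t,\Sigma)$.

On the disc $|t'-t|\le c/W(t)$ the roots are holomorphic and bounded. By the factorization just noted, the rescaled and normalized coefficients have nonzero limits. The proof of Lemma 2.1 therefore gives $|\sigma_j-\sigma_l|\le C|\sigma_j-\sigma_l|(t)$ on this disc, uniformly in $\vartheta$.

The proof of Proposition 3.1 now applies with $\beta=\sigma_j$ and with $\vartheta$ as a parameter. Together with Cauchy's estimates, it shows that $Q=P(t,D_t,\lambda\vartheta)$ and $\kappa_j=\lambda\sigma_j$ satisfy the hypotheses of Lemma 3.3 on $[0,T]\setminus\Sigma$. The constant is independent of $\vartheta$ and of $\lambda\ge2$.

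The set $\{W\le\lambda\}$ is a union of boundedly many intervals, and the integral of $W$ over it is $O(\log\lambda)$. On this set, $E$ and $\sum_{k<m}\lambda^{-k}|D_t^kU|$ are comparable up to fixed powers of $\lambda$. The complementary intervals have length $O(1/\lambda)$. Across each of them the latter quantity changes by a bounded factor, by Gronwall's inequality.

The fundamental matrix of $P(t,D_t,\xi)$ is therefore bounded by $C(1+|\xi|)^C$ between any two times in $[0,T]$. The Fourier transform and Duhamel's formula give well posedness in $H^\infty$, with a finite loss of derivatives. Holmgren's theorem gives uniqueness and finite propagation speed, and a partition of unity then gives well posedness in $C^\infty$. $\square$

## References

[1] M. D. Bronshtein, Smoothness of roots of polynomials depending on parameters, *Sibirsk. Mat. Zh.* 20 (1979).

[2] M. D. Bronshtein, The Cauchy problem for hyperbolic operators with characteristics of variable multiplicity, *Trudy Moskov. Mat. Obshch.* 41 (1980).

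[3] J. Chazarain, Opérateurs hyperboliques à caractéristiques de multiplicité constante, *Ann. Inst. Fourier* 24 (1974).

[4] F. Colombini, T. Nishitani, J. Rauch, Weakly hyperbolic systems by symmetrization, *Ann. Sc. Norm. Super. Pisa* (5) 19 (2019); arXiv:1508.03945.

[5] F. Colombini, N. Orrù, Well-posedness in $C^\infty$ for some weakly hyperbolic equations, *J. Math. Kyoto Univ.* 39 (1999).

[6] F. Colombini, S. Spagnolo, An example of a weakly hyperbolic Cauchy problem not well posed in $C^\infty$, *Acta Math.* 148 (1982).

[7] L. van den Dries, C. Miller, Geometric categories and o-minimal structures, *Duke Math. J.* 84 (1996).

[8] H. Flaschka, G. Strang, The correctness of the Cauchy problem, *Adv. Math.* 6 (1971).

[9] C. Garetto, M. Ruzhansky, On weakly hyperbolic equations with analytic principal part, arXiv:1301.3346.

[10] C. Garetto, B. Sabitbek, $C^\infty$ well-posedness of higher order hyperbolic pseudo-differential equations with multiplicities, arXiv:2405.04927.

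[11] V. Ivrii, V. Petkov, Necessary conditions for the Cauchy problem for non-strictly hyperbolic equations to be well-posed, *Russian Math. Surveys* 29 (1974).

[12] E. Jannelli, G. Taglialatela, Homogeneous weakly hyperbolic equations with time dependent analytic coefficients, *J. Differential Equations* 251 (2011).

[13] A. Lax, On Cauchy's problem for partial differential equations with multiple characteristics, *Comm. Pure Appl. Math.* 9 (1956).

[14] E. E. Levi, Caratteristiche multiple e problema di Cauchy, *Ann. Mat. Pura Appl.* 16 (1909).

[15] S. Mizohata, Y. Ohya, Sur la condition de E. E. Levi concernant des équations hyperboliques, *Publ. RIMS* 4 (1968).

[16] T. Nishitani, A necessary and sufficient condition for the hyperbolicity of second order equations with two independent variables, *J. Math. Kyoto Univ.* 24 (1984).

[17] T. Nishitani, Hyperbolicity of two by two systems with two independent variables, *Journées Équations aux dérivées partielles* (1998), no. 10.

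[18] S. Spagnolo, G. Taglialatela, The Cauchy problem for properly hyperbolic equations in one space variable, *J. Hyperbolic Differ. Equ.* 19 (2022).

[19] S. L. Svensson, Necessary and sufficient conditions for the hyperbolicity of polynomials with hyperbolic principal part, *Ark. Mat.* 8 (1969).

[20] S. Wakabayashi, On the Cauchy problem for hyperbolic operators of second order whose coefficients depend only on the time variable, *J. Math. Soc. Japan* 62 (2010).

[21] S. Wakabayashi, On the Cauchy problem for a class of hyperbolic operators whose coefficients depend only on the time variable, *Tsukuba J. Math.* 39 (2015).
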